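\documentclass[a4paper]{article}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\uft}{\ensuremath{\mathsf{UFT}}\xspace}
\newcommand{\uftm}{\ensuremath{\mathsf{UFT_M}}\xspace}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ex}{\mathbf{E}}

\title{Nearly Tight Approximations for Unsplittable Flow on Trees:\\ From Polynomial to Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \textsc{Unsplittable Flow on Trees}, which contains both \textsc{Demand Matching} and \textsc{Unsplittable Flow on a Path}. The input is a tree with edge capacities and $n$ paths with demands and profits, and we seek the most profitable set of paths that fits. The best published bounds are an $O(\log^2 n)$-approximation and {\bf APX}-hardness.

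We determine the tradeoff between running time and approximation ratio up to a lower-order factor. For every $0<\epsilon\le 1/2$ there is an $O(\log\frac1\epsilon)$-approximation running in time $2^{O(n^\epsilon)}$. Under the Exponential Time Hypothesis (ETH), every algorithm with this running time has ratio $\Omega(\log\frac1\epsilon/\log\log\frac1\epsilon)$.

At the polynomial-time end of the tradeoff, we prove hardness of approximation within $\Omega(\log\log n/\log\log\log n)$ unless {\bf NP} has quasi-polynomial time algorithms. Ratio $O(\log\log n)$ is attainable, even with an additional matroid constraint, so the approximation threshold is $(\log\log n)^{1-o(1)}$. It also follows that, under ETH, approximating the problem within a slowly growing factor is neither in {\bf P} nor {\bf NP}-hard.
\end{abstract}

\section{Introduction}

In a packing problem, tasks with given {\bf demands} compete for resources of limited {\bf capacity}. How well such a problem can be approximated depends on which sets of resources a task may request. Two patterns are known to be benign. If each task requests two resources we have \textsc{Demand Matching}, which has constant-factor approximations \cite{SV07}. Ahmadian and Friggstad \cite{AF17} obtain a small constant even when the chosen tasks must also be independent in a matroid. If the resources lie on a line and each task requests an interval we have \textsc{Unsplittable Flow on a Path}, which has a PTAS \cite{GMW22}.

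Our subject is the standard common generalization of these two problems. In \textsc{Unsplittable Flow on Trees} (\uft) we are given a tree $T=(V,E)$ with capacities $b_e>0$ and a set $J$ of $n$ tasks. Task $j$ has a path $P_j$ in $T$ with at least one edge, a demand $d_j>0$ and a profit $p_j>0$. A set $S\subseteq J$ is {\em feasible} if $\sum_{j\in S:\,e\in P_j}d_j\le b_e$ for every edge $e$, and we want a feasible set of maximum profit. \textsc{Demand Matching} is the case where $T$ is a star. Following \cite{AF17}, we also consider the matroidal version \uftm, in which $S$ must in addition be independent in a matroid on $J$ given by an independence oracle.

If no demand exceeds the smallest capacity, then \uft has a constant-factor approximation \cite{CMS07}. Without this {\em no-bottleneck assumption}, the best published ratio has been $O(\log^2 n)$ since 2009 \cite{CEK09}, and to our knowledge no published lower bound goes beyond {\bf APX}-hardness. We locate the best ratio, up to a factor logarithmic in the ratio itself, both for polynomial time and for time $2^{n^\epsilon}$.

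\subsection{Statements of Results and Techniques}

Logarithms are base 2, and $x(A)$ means $\sum_{i\in A}x_i$. We write $\OPT$ for the optimum profit and $\poly$ for a polynomial in the input size. Tasks that are infeasible on their own are discarded. ETH \cite{IP01} implies that \textsc{3SAT} with $\nu$ variables has no $2^{o(\nu)}$-time algorithm. Our algorithms are randomized and their guarantees hold in expectation. Our lower bounds extend to randomized algorithms under the randomized forms of their hypotheses.

Our main result is the following tradeoff.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(a)] For every $0<\epsilon\le1/2$, possibly depending on $n$, \uft has an $O(\log\frac1\epsilon)$-approximation running in time $2^{O(n^\epsilon)}\cdot\poly$. In the same time one can deterministically compute a number between $\OPT$ and $O(\log\frac1\epsilon)\cdot\OPT$.
\item[(b)] Assume ETH. There is a constant $c_0>0$ such that, for every sufficiently small fixed $\epsilon>0$, no algorithm for \uft running in time $2^{O(n^\epsilon)}\cdot\poly$ has ratio $c_0\log\frac1\epsilon/\log\log\frac1\epsilon$.
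\end{enumerate}
\end{theorem}

For polynomial time we have the corresponding pair of bounds.

\begin{theorem}\label{thm:poly}
\begin{enumerate}
\item[(a)] \uftm has a polynomial-time $O(\log\log n)$-approximation. The guarantee holds relative to the relaxation \eqref{lp} of Section~\ref{sec:lp}.
\item[(b)] There is a constant $c_1>0$ such that \uft has no approximation with ratio $c_1\log\log n/\log\log\log n$, even in quasi-polynomial time, unless all of {\bf NP} has quasi-polynomial time algorithms.
\end{enumerate}
\end{theorem}

Both lower bounds come from one reduction.

\begin{theorem}\label{thm:red}
There is a constant $C$ with the following property. Given an integer $t\ge2$ and a \textsc{3SAT} formula with $N\ge 2$ clauses, we can construct in time $N^{t^{Ct}}$ an instance of \uft such that $\OPT>t/2$ if the formula is satisfiable and $\OPT\le10$ otherwise.
\end{theorem}

In particular, every constant ratio is {\bf NP}-hard to achieve. Theorem~\ref{thm:main} shows that {\bf NP}-hardness is unlikely to extend any further, which explains the stronger hypothesis in Theorem~\ref{thm:poly}(b).

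\begin{corollary}\label{cor:inter}
Assume ETH, and let $\alpha(n)\ge 1$ be nondecreasing and unbounded with $\alpha(n)=o(\log\log n/\log\log\log n)$. Given a \uft instance and a number $g$, distinguishing $\OPT\ge g$ from $\OPT<g/\alpha(n)$ is neither possible in polynomial time nor {\bf NP}-hard under polynomial-time reductions.
\end{corollary}

We do not close the factor $\log\log\frac1\epsilon$ between the two parts of Theorem~\ref{thm:main}, or the factor $\log\log\log n$ in Theorem~\ref{thm:poly}.

The reduction builds $t$ nested levels of tasks. A task is usable only if the tasks of lower levels leave its path open. If the formula is satisfiable, each level earns profit 1 and destroys only a $1/t$ fraction of the profit of the lower levels. Otherwise, a level that earns profit $g$ must destroy roughly an $\Omega(g)$ fraction. One \textsc{Label Cover} test per level is too weak to force this, because opening a small random fraction of the labels may already pass the test. So each level runs many tests in series, and the tasks of every test continue to the bottom of the level. A random-walk argument shows that the tests cannot cheaply share the routes they open. This makes the gap linear in the number of levels, which is why the lower bounds are nearly tight.

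The algorithms start from an LP in which each task occupying much of an edge supplies a fractional cut that limits the other traffic on that edge. This turns the difficult capacity constraints into pairwise conflicts. We then give each task an interval of profit scales. Conflicts between tasks with disjoint intervals are cheap, and tasks whose intervals have about the same length can be rounded together with constant loss. There are $O(\log\log n)$ lengths up to factors of two, and only $O(\log\frac1\epsilon)$ of them exceed $\epsilon\log n$. A sparsification lemma leaves the remaining tasks to a dynamic program.

\subsection{Related Work}

Shepherd and Vetta \cite{SV07} introduced \textsc{Demand Matching}. Parekh \cite{P11} gave a 3-approximation, and Goemans and Pan \cite{GP26} recently reached $3/2+\sqrt2+\epsilon$. Ahmadian and Friggstad \cite{AF17} give a $25/3$-approximation with a matroid constraint and asymmetric demands, and a PTAS without the matroid in graphs excluding a fixed minor. On paths, the first constant ratio is due to Bonsma, Schulz and Wiese \cite{BSW14} and the PTAS to Grandoni, M\"omke and Wiese \cite{GMW22}.

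On trees, the problem is {\bf APX}-hard already with unit demands \cite{GVY97}. Chekuri, Ene and Korula \cite{CEK09} obtain ratio $O(\log^2n)$, and $O(\log n)$ for unit profits. Friggstad and Gao \cite{FG15} match the former bound relative to a polynomial-size LP. Adamaszek, Chalermsook, Ene and Wiese \cite{ACEW18} obtain $O(k\log n)$ on trees of pathwidth $k$, even for submodular objectives. Approximation in time $2^{n^\epsilon}$ has been studied for other problems, notably \textsc{Set Cover} \cite{CKW09} and \textsc{Unique Games} \cite{ABS15}.

Several of our ingredients have precedents. Grouping demands geometrically and resolving contention from the root down follows \cite{CMS07,CVZ14}. Dynamic programming over solutions with few tasks at each point is standard for unsplittable flow \cite{CCGK07}, and \cite{AF17} also pairs a sparsification lemma with a dynamic program. Recursive compositions of \textsc{Label Cover} were used by Halperin and Krauthgamer \cite{HK03} and by Chuzhoy and Naor \cite{CN06}. Attaching a copy of a gadget at each of its own leaves, and bounding profit by the measure of blocked leaves, resembles Walczak's weighted analysis of Burling graphs \cite{W15}.

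\section{Approximating Unsplittable Flow on Trees over Matroids}\label{sec:alg}

This section proves Theorem~\ref{thm:poly}(a), using lemmas stated generally enough to be reused in Section~\ref{sec:subexp}. After solving an LP, the algorithm has a partitioning phase and a pruning phase.

Root $T$ arbitrarily and let $\tp(j)$ be the highest vertex of $P_j$. If two paths intersect, then one of them contains the highest vertex of the other. We regard a path as a set of vertices or of edges as convenient.

\subsection{The Relaxation}\label{sec:lp}

Task $j$ is {\bf large} on an edge $e$ if $e\in P_j$ and $d_j>b_e/4$. For a path $Q$ in $T$, let
\[W(Q)=\{f\in Q: b_f\ge96\min\nolimits_{e\in Q}b_e\}.\]
Note that $Q'\subseteq Q$ implies $W(Q')\subseteq W(Q)$. Let $r$ be the rank function of the matroid, with $r(A)=|A|$ for plain \uft. The LP has nonnegative variables $x_j$ for each task, $z^{j,e}_f$ for each $j$ large on $e$ and each $f\in E$, and $w_{j,Q}$ for each task $j$ and path $Q$.
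\begin{align}
\max\quad \textstyle\sum_j p_jx_j& \tag{{\bf LP-T}}\label{lp}\\
\textstyle\sum_{j:\,e\in P_j}d_jx_j&\le b_e&&\forall e\in E\label{c:cap}\\
\textstyle\sum_f b_fz^{j,e}_f&\le8(b_e-d_j)x_j&&\forall j\text{ large on }e\label{c:cut}\\
w_{j,Q}+z^{j,e}(W(Q))&\ge x_j&&\forall Q,\ e\in Q,\ j\text{ large on }e\label{c:block}\\
\textstyle\sum_{j:\,v\in P_j}w_{j,Q}&\le54&&\forall Q,\ v\in V\label{c:few}\\
x(A)&\le r(A)&&\forall A\subseteq J\notag
\end{align}
A tree has $O(|V|^2)$ paths and rank constraints can be separated, so \eqref{lp} can be solved in polynomial time. Denote its optimum by $\LP$.

\begin{lemma}\label{lem:valid}
The indicator vector of every feasible set $S$ extends to a solution of \eqref{lp}.
\end{lemma}
\begin{proof}
All variables of tasks outside $S$ are 0. Let $j\in S$ be large on $e$. For each other task $i\in S$ using $e$, walk along $P_i$ in each of the two directions, starting with $e$ itself, and mark the first edge on which $i$ is large, if there is one. Let $z^{j,e}$ be the indicator of the marked edges. Task $i$ marks at most two edges, each of capacity below $4d_i$, and these tasks have total demand at most $b_e-d_j$. So \eqref{c:cut} holds. Set $w_{j,Q}=1$ if \eqref{c:block} requires it, and $w_{j,Q}=0$ otherwise.

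It remains to check \eqref{c:few}. A path that contains $v$ and an edge of $Q$ also contains the vertex of $Q$ nearest to $v$, so we may assume $v\in Q$. Then $v$ splits $Q$ into at most two arms. Fix an arm and consider the tasks of $S$ that contain $v$ and are large somewhere on the arm. For each, take the farthest edge of the arm on which it is large. Number these tasks $1,2,\dots$ so that their edges $e_1,e_2,\dots$ have nonincreasing distance from $v$.

Tasks $1,\dots,s$ all use $e_s$. Hence $D_s:=d_1+\dots+d_s\le b_{e_s}<4d_s$, which gives $D_s>\frac43D_{s-1}$. If task 27 exists, then
\[d_{27}>\tfrac14(\tfrac43)^{26}d_1>\tfrac1{16}(\tfrac43)^{26}b_{e_1}>96\,b_{e_1}.\]
Suppose a task $s>27$ is large on an edge $e$ of the arm. Task 27 uses $e$, and its walk from $e$ away from $v$ marks an edge $f\in Q$ no later than $e_{27}$. As $b_f\ge d_{27}$, we have $f\in W(Q)$. So at most 27 tasks per arm need $w_{j,Q}=1$.
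\end{proof}

We now normalize the profits. Let $H=\lceil\log 2n\rceil$ and scale so that the largest profit is $2^H$. Discard the tasks of profit below 1 and round the other profits down to powers of 2. Since $\LP\ge\OPT\ge2^H\ge2n$, this reduces $\OPT$ and $\LP$ by a factor of at most 4. From now on $p_j=2^{\omega_j}$ with $\omega_j\in\{0,\dots,H\}$.

For the rest of this section fix any solution $(x,z,w)$ of \eqref{lp}, and ignore tasks with $x_j=0$.

\begin{definition}
Task $j$ {\bf blocks} a path $Q$ at $e\in Q$ if $j$ is large on $e$ and $z^{j,e}(W(Q))<x_j/2$. A {\bf conflict} is an ordered pair $(i,j)$ of distinct tasks such that $j$ blocks $P_i$ at some edge. For $A\subseteq J$ let
\[\val(A)=\sum_{j\in A}p_jx_j,\qquad \con(A)=\sum_{\text{conflicts }(i,j)\in A\times A}x_ix_j\min\{p_i,p_j\}.\]
\end{definition}

Put $c=108$. The partitioning phase uses only two properties of blocking. The first follows from the monotonicity of $W$, and the second from \eqref{c:block} and \eqref{c:few}.
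\begin{itemize}
\item[(B1)] If $j$ blocks $Q$ at $e$, then $j$ blocks every subpath of $Q$ containing $e$.
\item[(B2)] For every path $Q$ and vertex $v$, $x(\{j: v\in P_j,\ j\text{ blocks }Q\})\le c$.
\end{itemize}

\subsection{Partitioning Phase}

Call $G\subseteq J$ a {\bf group} if $\con(G)\le32c\cdot\val(G)$. We find groups with the help of small separators.

For $y\in\mathbb R^V_{\ge0}$ and $\theta>0$, a {\bf $(y,\theta)$-net} is a set $Z\subseteq V$ of size at most $2y(V)/\theta$ that is closed under lowest common ancestors and meets every path $Q$ with $y(Q)\ge\theta$. To find one, repeatedly select a deepest vertex whose remaining subtree has $y$-weight at least $\theta$, and delete that subtree. Then close the selected set under lowest common ancestors, which at most doubles its size.

By closure, each component of $T-Z$ has at most two neighbours in $Z$. A {\bf segment} is a path joining two vertices of $Z$ with no interior vertex in $Z$. Each segment joins a vertex of $Z$ to its nearest proper ancestor in $Z$, so there are at most $|Z|$ segments. A task {\bf touches} $Z$ if its path meets $Z$, and is {\bf exposed} if it blocks a segment.

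\begin{lemma}\label{lem:net}
For any net $Z$:
\begin{enumerate}
\item[(i)] The exposed tasks that touch $Z$ have total $x$-value at most $2c|Z|$.
\item[(ii)] Any set of unexposed tasks that touch $Z$ is a group.
\item[(iii)] Any set of exposed tasks that do not touch $Z$ is a group.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A path that uses an edge of a segment and avoids both of its endpoints stays inside a component of $T-Z$. So each task in question contains an endpoint of a segment that it blocks. Apply (B2) to both endpoints of every segment.

(ii) Let $i,j$ be such tasks, where $j$ blocks $P_i$ at $e$. The part of $P_i$ between its first and last vertex in $Z$ is a union of segments, so by (B1) it does not contain $e$. Thus $e$ has an endpoint in a component of $T-Z$ containing an end of $P_i$. Since $j$ touches $Z$, it contains a neighbour of this component. For fixed $i$ there are at most four such neighbours, so by (B2) these tasks $j$ have $x$-value at most $4c$. Hence $\con\le4c\cdot\val$.

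(iii) The tasks in question that contain a given vertex $v$ lie in one component of $T-Z$. Only one segment has edges in this component, so by (B2) they have $x$-value at most $c$. Charge each conflict to a member whose top vertex lies on the path of the other. Task $i$ is charged at most $2c\,p_ix_i$.
\end{proof}

Next we show when groups can be combined. Fix $y\in\mathbb R^V_{\ge0}$ such that
\begin{equation}\label{eq:y}
y_v\ge\val(\{j:\tp(j)=v\})\quad\text{for all }v,\qquad\text{and}\qquad y(V)\le16^H.
\end{equation}
Let $R_j=y(P_j)$. Let $L_j$ be the largest value of $\min\{y(Q'),y(Q'')\}$ over all $Q$ and $e$ such that $j$ blocks $Q$ at $e$, where $Q',Q''$ are the two components of $Q-e$. If $j$ blocks nothing, let $L_j=0$. The {\bf interval} of $j$ is
\[I_j=[\,\omega_j,\ \log\max\{p_j,R_j,L_j\}\,].\]
Its length $|I_j|$ is at most $4H$. A {\bf class} is a union of disjoint groups such that tasks from different groups have disjoint intervals.

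\begin{lemma}\label{lem:far}
If $A_1,\dots,A_m$ are disjoint classes, then $\sum_s\con(A_s)\le36c\cdot\val(J)$.
\end{lemma}
\begin{proof}
Conflicts inside groups contribute at most $32c\cdot\val(J)$. So it suffices to show, for each task $i$, that $\sum_jx_j\min\{p_i,p_j\}\le(3c+3)p_i$, where $j$ ranges over the tasks that block $P_i$ and have $I_j\cap I_i=\emptyset$.

By (B2), the tasks $j$ containing $\tp(i)$ contribute at most $cp_i$. All others have $\tp(j)\in P_i$, so by \eqref{eq:y} they satisfy $\sum_j p_jx_j\le R_i$. Those with $I_j$ above $I_i$ have $p_j>R_i$. Their total $x$-value is therefore at most 1, and they contribute at most $p_i$.

Those with $I_j$ below $I_i$ have $L_j<p_i$. Let $Q_1$ and $Q_2$ be the longest prefix and suffix of $P_i$ of $y$-weight below $p_i$; these may be empty. The edge at which $j$ blocks $P_i$ has an endpoint in some $Q_a$. If $\tp(j)\in Q_a$, then $p_jx_j$ is counted in $y(Q_a)<p_i$. Otherwise $P_j$ contains the vertex of $P_i-Q_a$ adjacent to $Q_a$, and (B2) applies. So each $a\in\{1,2\}$ contributes at most $(1+c)p_i$.
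\end{proof}

Let $h\ge2$ be an even integer. Call $j$ {\bf long} if $|I_j|\ge h$ and {\bf short} otherwise.

\begin{lemma}\label{lem:long}
In polynomial time we can discard a set $X$ of long tasks with $\val(X)\le8c(H+1)2^{-h/2}y(V)$ and partition the other long tasks into $O(\log(2+H/h))$ classes.
\end{lemma}
\begin{proof}
For $\ell\in\{h,2h,4h,\dots\}$ with $\ell\le4H$ and integers $a\ge1$, let
\[J_{\ell,a}=\{j:\ \ell\le|I_j|<2\ell,\ \ (a-1)\ell/2\le\omega_j<a\ell/2\}.\]
Put $\theta=2^{(a+1)\ell/2}$ and take a $(y,\theta)$-net $Z$. Each $j\in J_{\ell,a}$ has $p_j\le2^{-\ell/2}\theta$ and $\max\{R_j,L_j\}\ge\theta$. If $R_j\ge\theta$, then $j$ touches $Z$. If $L_j\ge\theta$, then $j$ blocks a path at an edge with vertices of $Z$ on both sides, so $j$ is exposed by (B1).

Discard the tasks of $J_{\ell,a}$ that have both properties. By Lemma~\ref{lem:net}(i), this costs at most $2c|Z|\cdot2^{-\ell/2}\theta\le4c\,2^{-\ell/2}y(V)$. For each $\ell$, at most $H+1$ sets $J_{\ell,a}$ are nonempty. Summing over $\ell$ gives the bound on $\val(X)$.

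By Lemma~\ref{lem:net}(ii) and (iii), the rest of $J_{\ell,a}$ splits into two groups. Its intervals lie in $[(a-1)\ell/2,(a+4)\ell/2)$. So groups with the same $\ell$ and with distinct values of $a$ that agree modulo 5 can share a class. This gives ten classes for each $\ell$.
\end{proof}

\begin{lemma}\label{lem:short}
In polynomial time we can discard a set $X$ of short tasks with $\val(X)\le\val(J)/4$ and partition the other short tasks into $2h$ classes.
\end{lemma}
\begin{proof}
Let $J_\omega$ be the set of short tasks of profit $2^\omega$. Put $y'_v=x(\{j\in J_\omega:\tp(j)=v\})$ and take a $(y',16c)$-net $Z$. Discard the exposed tasks of $J_\omega$ that touch $Z$. Their $x$-value is at most $2c|Z|\le x(J_\omega)/4$. The other tasks of $J_\omega$ that touch $Z$ form a group by Lemma~\ref{lem:net}(ii).

The tasks $i\in J_\omega$ that avoid $Z$ have $y'(P_i)<16c$. Charge each conflict among them to a member whose path contains the top of the other. Task $i$ is charged at most $32c\,p_ix_i$, so these tasks also form a group. The intervals of $J_\omega$ lie in $[\omega,\omega+h)$, so two classes suffice for each residue of $\omega$ modulo $h$.
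\end{proof}

\subsection{Pruning Phase}

The next lemma shows that, once conflicts are removed, only a coarse bound on the loads is needed.

\begin{lemma}\label{lem:feas}
Suppose $S$ contains no conflict and, for every edge $e$ and every $\tau>0$,
\begin{equation}\label{eq:load}
\sum_{i\in S:\ e\in P_i,\ d_i\le\tau}d_i\le b_e/32+3\tau .
\end{equation}
Then $S$ satisfies all capacities.
\end{lemma}
\begin{proof}
If no task of $S$ is large on $e$, use \eqref{eq:load} with $\tau=b_e/4$. Otherwise let $j\in S$ be large on $e$. Every other $i\in S$ using $e$ has $z^{j,e}(W(P_i))\ge x_j/2$. If $f\in W(P_i)$ then $d_i\le b_f/96$, because $i$ is feasible on its own. So by \eqref{eq:load}, the tasks $i\in S$ with $f\in W(P_i)$ have total demand at most $b_f/16$. Using \eqref{c:cut},
\[\sum_{i\in S-j:\ e\in P_i}d_i\le\frac2{x_j}\sum_fz^{j,e}_f\sum_{i\in S:\,f\in W(P_i)}d_i\le\frac1{8x_j}\sum_fb_fz^{j,e}_f\le b_e-d_j.\qedhere\]
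\end{proof}

Say a task has {\em size} $a\in\mathbb Z$ if its demand lies in $(2^{a-1},2^a]$. Let $x_{a,e}$ be the total $x$-value of the tasks of size $a$ that use $e$, and define the quota $u_{a,e}=\lceil x_{a,e}/64\rceil$. Order the tasks by nondecreasing depth of their top vertices. Put $\gamma=1/(288c)$.

\begin{algorithm}[ht]
\caption{Sampling and pruning, given classes $A_1,\dots,A_m$}\label{alg:prune}
\begin{algorithmic}[1]
\State choose $A$ uniformly from $A_1,\dots,A_m$
\State form $S_0$ by sampling each $j\in A$ independently with probability $\gamma x_j$
\State mark each $i\in S_0$, of size $a$ say, for which some $e\in P_i$ is used by at least $u_{a,e}$ earlier tasks of size $a$ in $S_0$
\State mark all tasks outside one maximum-profit independent subset of $S_0$
\State for each conflict in $S_0$, mark a member of minimum profit
\State \Return the set $S$ of unmarked tasks of $S_0$
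\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:prune}
If $A_1,\dots,A_m$ are disjoint classes with $\sum_s\val(A_s)\ge\val(J)/2$, then Algorithm~\ref{alg:prune} returns a feasible set with expected profit at least $\gamma\,\val(J)/(8m)$.
\end{lemma}
\begin{proof}
The set $S$ is independent, has no conflict and respects all quotas. By \eqref{c:cap}, $\sum_a2^ax_{a,e}\le2b_e$. So the left side of \eqref{eq:load} is at most
\[\sum_{a:\,2^{a-1}<\tau}\Big(\frac{x_{a,e}}{64}+1\Big)\min\{2^a,\tau\}\le\frac{b_e}{32}+3\tau,\]
and $S$ is feasible by Lemma~\ref{lem:feas}.

Now fix $A$, so that $\Ex[p(S_0)]=\gamma\,\val(A)$. We bound the profit lost in each marking step.

For step 3, split $P_i$ at its top into at most two descending paths. An earlier task that uses an edge of such a path also uses all its higher edges. So for each quota value $u\ge1$, only the highest edge with this quota on each descending path matters. The expected number of sampled tasks of size $a$ on that edge is at most $64\gamma u$. Hence $u$ or more earlier ones are sampled with probability at most $(64\gamma u)^u/u!\le(174\gamma)^u$. Given $i\in S_0$, step 3 thus marks $i$ with probability at most $2\sum_{u\ge1}(174\gamma)^u<1/4$.

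For step 4 we use a result of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ14}. If $x$ lies in a matroid polytope and each $j$ is sampled independently with probability $\gamma x_j$, where $0<\gamma\le1$, then the best independent subset of the sample has expected profit at least $(1-\exp(-\gamma))\sum_jp_jx_j$. So step 4 loses at most $\gamma^2\val(A)/2\le\gamma\,\val(A)/4$ in expectation.

Step 5 loses at most $\gamma^2\con(A)$ in expectation. Averaging over $A$ and applying Lemma~\ref{lem:far},
\[\Ex[p(S)]\ge\frac1m\sum_s\Big(\frac\gamma2\val(A_s)-\gamma^2\con(A_s)\Big)\ge\Big(\frac\gamma4-36c\gamma^2\Big)\frac{\val(J)}m=\frac{\gamma\,\val(J)}{8m}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(a)]
Take an optimal solution of \eqref{lp}, and let $y_v=\val(\{j:\tp(j)=v\})$. Then $y(V)=\val(J)=\LP\le n2^H$, so \eqref{eq:y} holds. Let $h=2\lceil\log(32c(H+1))\rceil$. Lemmas~\ref{lem:long} and~\ref{lem:short} each discard at most $\val(J)/4$, and together they produce $O(\log H)=O(\log\log n)$ classes. Apply Lemma~\ref{lem:prune}.
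\end{proof}

\section{Hardness of Approximating Unsplittable Flow on Trees}\label{sec:hard}

In this section we prove Theorem~\ref{thm:red} and derive the lower bounds. A \textsc{Label Cover} instance consists of a $\Delta$-regular graph $(U,F)$, a label set $[q]$, and a set of allowed label pairs for each edge. A labelling of $U$ satisfies an edge if it gives its endpoints an allowed pair.

\begin{theorem}[PCP theorem and parallel repetition \cite{ALMSS98,R98,F98}]\label{thm:lc}
For $0<\delta\le1/2$, a \textsc{3SAT} formula with $N\ge2$ clauses can be transformed in time $N^{O(\log(1/\delta))}$ into a \textsc{Label Cover} instance with $q\le\delta^{-O(1)}$ such that the following holds. If the formula is satisfiable, some labelling satisfies all edges. Otherwise, no labelling satisfies more than $\delta|F|$ edges.
\end{theorem}

The usual statement gives a biregular bipartite graph. To make it regular, replace each vertex by as many copies as its degree and each edge by a complete bipartite graph. By averaging over choices of copies, the optimum fraction of satisfied edges does not change.

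Apply Theorem~\ref{thm:lc} with $\delta=t^{-3}$, and add unused labels so that $t$ divides $q$. Set
\[D=q/t,\qquad B=t^2q^2.\]

\subsection{The Construction}

We build rooted trees with tasks $G_0,G_1,\dots,G_t$, and output $G_t$. In each tree, vertices of equal depth have equally many children. So the {\bf random walk} that starts at the root and repeatedly moves to a uniformly random child is uniform at every depth.

The tree $G_0$ is a single edge with no tasks. A {\bf fan} is a tree of depth two. Its root has one child for each $u\in U$, called {\bf hub} $u$. Hub $u$ has one child for each $a\in[q]$, called {\bf tip} $(u,a)$. To add a {\bf layer} of copies of a tree, we identify each current leaf with the root of a new copy. A {\bf stack} consists of $B$ consecutive layers of copies of $G_m$.

\paragraph{The tree $G_{m+1}$.} Start from a single vertex and perform $D$ {\bf rounds}, each adding a layer of fans and then a stack. Then add $D$ further stacks. The result is the {\bf trunk}. A root-leaf path in the trunk crosses $D$ fans and $2D$ stacks. Let $\Lambda$ be the number of leaves of the trunk. Finally, give each trunk leaf $K=D\Delta q\Lambda$ children.

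\paragraph{Old tasks.} Each copy of $G_m$ in the trunk keeps its tasks. Their profits are divided by $2DB$ times the number of copies in that layer.

\paragraph{New tasks.} Consider a fan from one of the $D$ rounds, and let $\lambda$ be the number of trunk leaves below each of its tips. Take any edge $uv\in F$, any allowed pair $(a,a')$ for it, any trunk leaf below tip $(u,a)$ and any trunk leaf below tip $(v,a')$. Create $\Lambda/\lambda$ tasks, each running from a child of the first trunk leaf to a child of the second. These tasks {\em belong} to the fan. In total, $\lambda\Lambda$ tasks are created for this pair of tips.

A trunk leaf is involved in at most $\Delta q\Lambda$ tasks per round. So we can choose the endpoints of all new tasks to be distinct. The first and last edge of a new task are its {\bf ports}. Old tasks keep the ports they had in $G_m$.

Each new task has profit $2q^2/(K\Lambda)$. The round of our fan has $\Lambda/(|U|q\lambda)$ fans, and $|F|=\Delta|U|/2$. Therefore
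\begin{equation}\label{eq:unit}
|F|\lambda\Lambda\text{ new tasks have total profit }\ \frac{|U|q\lambda}{D\Lambda}=\frac1{D\cdot(\text{number of fans in the round})}.
\end{equation}

\paragraph{Feasibility.} Call a set $S$ of tasks of $G_m$ {\bf valid} if the following hold.
\begin{itemize}
\item[(V1)] No task of $S$ uses a port of another task of $S$.
\item[(V2)] For every fan, at any depth of the recursion, each hub is used by at most $\Delta\lambda\Lambda$ tasks of $S$ that belong to this fan. Here $\lambda$ and $\Lambda$ are the values used when these tasks were created.
\end{itemize}

\begin{lemma}\label{lem:realize}
There are integer demands and capacities for $G_t$ under which the feasible sets are exactly the valid sets.
\end{lemma}
\begin{proof}
A task has type $(m,s)$ if it is a new task of a copy of $G_m$ and belongs to a fan of round $s$. Order the $tD$ types by decreasing $m$ and then by increasing $s$. Give the tasks of the $i$-th type demand $(2n)^i$. Each demand then exceeds the total demand of all tasks of earlier types.

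A port of task $j$ gets capacity $d_j$. Any other task using it is a new task of an enclosing copy, and so has an earlier type. The capacity is therefore violated exactly when $j$ and another task using the port are both chosen.

An edge from the root of a fan to a hub gets capacity $(\Delta\lambda\Lambda+1)d-1$, where $d$ is the demand of the tasks belonging to the fan. Any other task using it comes from an earlier round or an enclosing copy, and so has an earlier type. This capacity therefore expresses (V2). Every other edge gets capacity equal to the sum of all demands.
\end{proof}

Let $S$ be valid in $G_{m+1}$. For a copy $X$ of $G_m$, the tasks of $S$ from $X$ form a valid set. Write $p_X$ for their profit before scaling. For a fan $\Phi$ of the $D$ rounds, write $g_\Phi$ for the number of tasks of $S$ belonging to $\Phi$, divided by $|F|\lambda\Lambda$. By \eqref{eq:unit},
\begin{equation}\label{eq:walk}
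p(S)=\Ex\Big[\frac1D\sum_{\Phi}g_\Phi\Big]+\Ex\Big[\frac1{2DB}\sum_Xp_X\Big],
\end{equation}
where the sums range over the $D$ fans and the $2DB$ copies of $G_m$ crossed by the random walk.

\subsection{Completeness}

\begin{lemma}\label{lem:yes}
If some labelling satisfies all edges, then $G_t$ has a valid set of profit more than $t/2$.
\end{lemma}
\begin{proof}
Let $Y_m$ be the maximum profit of a valid set in $G_m$. Call tip $(u,a)$ {\em correct} if the labelling assigns $a$ to $u$. In $G_{m+1}$, choose all new tasks created for pairs of correct tips. This satisfies (V2) and gives $g_\Phi=1$ for all fans of the $D$ rounds.

These tasks use edges only of those copies of $G_m$ that lie below a correct tip. In each layer, such copies form at most a $D/q=1/t$ fraction. In every other copy choose an optimal valid set. By \eqref{eq:walk}, $Y_{m+1}\ge1+(1-1/t)Y_m$. Hence $Y_t\ge t(1-(1-1/t)^t)>t/2$.
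\end{proof}

\subsection{Soundness}

Given a valid set $S$, call an edge {\bf closed} if it is a port of a task in $S$. We first observe that profit cannot be earned without closing edges.

\begin{lemma}\label{lem:closed}
If $S$ is valid in $G_m$ and the random walk meets a closed edge with probability $\beta$, then $p(S)\le mq^2\beta$.
\end{lemma}
\begin{proof}
The case $m=0$ is trivial. In $G_{m+1}$, each chosen new task closes two of the $K\Lambda$ leaf edges. So the new tasks have profit at most $q^2\beta$. By induction, $\Ex[p_X]\le mq^2\beta$ for the copy $X$ crossed in any one layer. By \eqref{eq:walk}, the old tasks then have profit at most $mq^2\beta$.
\end{proof}

\begin{lemma}\label{lem:no}
Suppose no labelling satisfies more than $|F|/t^3$ edges. Then for $0\le m\le t$, every valid set in $G_m$ has profit at most $M_m:=8+2m/t$.
\end{lemma}
\begin{proof}
The case $m=0$ is trivial. Assume the bound for some $m<t$, and let $S$ be valid in $G_{m+1}$. Say a stack is {\em clear} if the random walk meets no closed edge in it. Define $\varphi\in[0,1]$ so that the expected number of clear stacks is $2D\varphi$. We show that the old tasks earn at most $(1-\varphi)M_m+1/t$ and the new tasks at most $8\varphi+1/t$. Since $M_m\ge8$, this gives $p(S)\le M_m+2/t$, as required.

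\medskip\noindent{\bf Old tasks.}
Fix a stack, and let $X_1,\dots,X_B$ be the copies of $G_m$ that the walk crosses in it. Let $O_k$ be the event that it meets no closed edge in $X_1,\dots,X_{k-1}$. This event is determined by the time the walk enters $X_k$. So by Lemma~\ref{lem:closed},
\[\Ex[p_{X_k}\mathbf 1_{O_k}]\le tq^2\Pr[\text{the first closed edge met in the stack lies in }X_k].\]
These probabilities sum to at most 1 over $k$. If $O_k$ fails, then the stack is not clear, and we use $p_{X_k}\le M_m$. Thus
\[\Ex\Big[\frac1B\sum_kp_{X_k}\Big]\le M_m\Pr[\text{the stack is not clear}]+\frac{tq^2}B .\]
As $tq^2/B=1/t$, averaging over the $2D$ stacks gives the bound for old tasks.

\medskip\noindent{\bf New tasks of one fan.}
For a trunk vertex $v$, let $f(v)$ be the fraction of the trunk leaves below $v$ that are reachable from $v$ without using a closed edge. Call a hub $u$ {\em rich} if $f(u)>1/D$. Fix a fan $\Phi$ of the $D$ rounds, and let $\rho_\Phi$ be the fraction of its hubs that are rich. By (V2), at most $\rho_\Phi|U|\Delta\lambda\Lambda=2\rho_\Phi|F|\lambda\Lambda$ chosen tasks of $\Phi$ use a rich hub of $\Phi$.

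By (V1), a chosen new task uses no closed edge of the trunk. So at most $f(u,a)f(v,a')\lambda\Lambda$ tasks are chosen for the tips $(u,a)$ and $(v,a')$. If $u$ is not rich, then $\sum_af(u,a)=qf(u)\le t$. We can therefore label the vertices independently at random so that each such $u$ receives each label $a$ with probability at least $f(u,a)/t$. The expected number of satisfied edges is at most $|F|/t^3$, so
\[\sum_{\substack{uv\in F\\ u,v\text{ not rich}}}\ \sum_{(a,a')\text{ allowed}}f(u,a)f(v,a')\le\frac{|F|}t.\]
Hence $g_\Phi\le2\rho_\Phi+1/t$. By \eqref{eq:walk}, the new tasks have profit at most
\begin{equation}\label{eq:rich}
\frac2D\,\Ex[\text{number of rounds in which the walk visits a rich hub}]+\frac1t .
\end{equation}

\medskip\noindent{\bf Counting rich hubs.}
Call round $s$ {\em fresh} if $s=1$ or the stack of round $s-1$ is not clear. Each other round directly follows a clear stack. So the expected number of rounds that are not fresh is at most $2D\varphi$.

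Let $\mathcal A_s$ be the event that round $s$ is fresh and its hub is rich. Let $\mathcal B_s\subseteq\mathcal A_s$ be the event that, in addition, the walk meets no closed edge from this hub to the end of the trunk. The event $\mathcal A_s$ is determined when the walk reaches the hub, so $\Pr[\mathcal B_s]\ge\Pr[\mathcal A_s]/D$.

If $\mathcal B_s$ occurs, then no later round is fresh. So the events $\mathcal B_s$ are disjoint. Each of them also makes the last $D$ stacks clear. Therefore
\[2D\varphi\ \ge\ D\sum_s\Pr[\mathcal B_s]\ \ge\ \sum_s\Pr[\mathcal A_s].\]
The expectation in \eqref{eq:rich} is thus at most $4D\varphi$, and the new tasks earn at most $8\varphi+1/t$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Lemmas~\ref{lem:realize}, \ref{lem:yes} and~\ref{lem:no} give the gap, since $M_t=10$. It remains to bound the size. If $G_m$ has $\ell_m$ leaves, then $\ell_0=1$ and
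\[\ell_{m+1}=D\Delta q\,\big((|U|q)^D\,\ell_m^{2DB}\big)^2 .\]
We have $q,D,B\le t^{O(1)}$ and $|U|\Delta\le N^{O(\log t)}$. So $\log\ell_{m+1}\le t^{O(1)}(\log\ell_m+\log N)$, which gives $\ell_t\le N^{t^{O(t)}}$. The depth of $G_t$ is $t^{O(t)}$. Distinct tasks have distinct ports, so there are no more tasks than edges. All numbers have $t^{O(t)}\log N$ bits, and the instance can be written down in time $N^{t^{O(t)}}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}(b) and~\ref{thm:poly}(b)]
A $(t/20)$-approximation distinguishes the two cases of Theorem~\ref{thm:red}.

For Theorem~\ref{thm:main}(b), take the largest $t$ with $t^{Ct}\le1/(4\epsilon)$. Then $t=\Theta(\log\frac1\epsilon/\log\log\frac1\epsilon)$ and $n^\epsilon\le N^{1/4}$. A formula with $\nu$ variables has $N=O(\nu^3)$ distinct clauses, so we would decide it in time $2^{O(\nu^{3/4})}$.

For Theorem~\ref{thm:poly}(b), take the largest $t$ with $t^{Ct}\le\log N$. The reduction runs in time $N^{\log N}$, so $\log\log n\le2\log\log N$, while $t=\Theta(\log\log N/\log\log\log N)$.
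\end{proof}

\section{Unsplittable Flow on Trees in Subexponential Time}\label{sec:subexp}

Here we prove Theorem~\ref{thm:main}(a) and Corollary~\ref{cor:inter}. There is no matroid in this section, and profits are normalized as in Section~\ref{sec:lp}.

For large $h$, Lemma~\ref{lem:long} needs few classes. However, whether a task is long depends on the LP solution, which may be unrelated to the optimum solution. So we split the tasks beforehand. One part will be long for every LP solution, given a suitable $y$. The other part will be sparse in every feasible solution.

\subsection{A Sparsification Lemma}

Call a set of tasks {\bf $k$-thin} if every vertex lies on at most $k$ of its paths.

\begin{lemma}\label{lem:sparse}
Given an integer $h\ge1$, we can find in polynomial time a vector $y^0\in\mathbb R^V_{\ge0}$ with $y^0(V)\le(H+1)\LP$ and a partition of $J$ into {\bf global} and {\bf local} tasks such that:
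\begin{itemize}
\item every global task $j$ has $y^0(P_j)\ge2^hp_j$;
\item every feasible set of local tasks is $(H+1)2^h$-thin.
\end{itemize}
\end{lemma}
\begin{proof}
For $V'\subseteq V$, let $\LP(V')$ be the optimum of \eqref{lp} when only tasks whose paths lie in $V'$ may have nonzero variables. This function is monotone. Without a matroid, the rank constraints reduce to $x_j\le1$, so every constraint involves only tasks through one common vertex. Solutions for disjoint vertex sets can therefore be added. That is, $\sum_s\LP(V_s)\le\LP$ for disjoint sets $V_s$.

For each $\omega\in\{0,\dots,H\}$ we build a set $Z_\omega$, starting from the whole tree. Repeatedly take a deepest vertex whose remaining subtree $V'$ has $\LP(V')\ge2^{\omega+h}$, add it to $Z_\omega$, and delete $V'$. The deleted sets are disjoint, so $2^{\omega+h}|Z_\omega|\le\LP$. Every component $V'$ of $T-Z_\omega$ has $\LP(V')<2^{\omega+h}$.

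Let $y^0_v=\sum_{\omega:\,v\in Z_\omega}2^{\omega+h}$, and call $j$ global if $P_j$ meets $Z_{\omega_j}$. The bounds on $y^0(V)$ and $y^0(P_j)$ are immediate.

Let $S$ be a feasible set of local tasks, and fix $v$ and $\omega$. The tasks of $S$ that have profit $2^\omega$ and contain $v$ lie in a single component of $T-Z_\omega$. By Lemma~\ref{lem:valid} their total profit is below $2^{\omega+h}$, so there are fewer than $2^h$ of them. Summing over $\omega$ completes the proof.
\end{proof}

\subsection{A Dynamic Programming Algorithm}

\begin{lemma}\label{lem:dp}
A maximum-profit feasible $k$-thin set can be found in time $n^{O(k)}\cdot\poly$.
\end{lemma}
\begin{proof}
A state is a vertex $v$ together with a set $A$ of at most $k$ tasks containing $v$. Let $T_v$ be the subtree rooted at $v$. Let $\mathrm{best}(v,A)$ be the maximum profit of a set of tasks meeting $T_v$ whose members through $v$ are exactly $A$, subject to the capacity and thinness constraints inside $T_v$.

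For a child $v'$ of $v$, call $(v',A')$ compatible with $(v,A)$ if $A$ and $A'$ contain the same tasks using the edge $vv'$ and these tasks fit on that edge. A task that meets the subtrees of two children contains $v$, so the children can be treated independently:
\[\mathrm{best}(v,A)=p(A)+\sum_{v'\text{ child of }v}\ \max_{A'\text{ compatible}}\big(\mathrm{best}(v',A')-p(A\cap A')\big).\]
An empty maximum is $-\infty$. There are $n^{O(k)}$ states per vertex, and the answer is the best state at the root.
\end{proof}

\subsection{Combining the Two Algorithms}

\begin{algorithm}[ht]
\caption{Approximating \uft, given an even integer $h$}\label{alg:sub}
\begin{algorithmic}[1]
\State compute $y^0$ and the global tasks by Lemma~\ref{lem:sparse}
\State $S_1\gets$ a maximum-profit feasible $(H+1)2^h$-thin set
\State solve \eqref{lp} restricted to the global tasks, obtaining $x$
\State $y_v\gets y^0_v+\val(\{j:\tp(j)=v\})$ for each $v\in V$
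\State form classes by Lemma~\ref{lem:long}, and let $S_2$ be the output of Algorithm~\ref{alg:prune} on them
\State \Return the better of $S_1$ and $S_2$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We may assume $n$ exceeds any fixed constant. By Theorem~\ref{thm:poly}(a), $\LP\le O(\log H)\cdot\OPT$. So there is an explicit $h_0=O(\log H)$ such that every $h\ge h_0$ satisfies
\begin{equation}\label{eq:h}
2^h\ge(H+1)^2\qquad\text{and}\qquad8c(H+1)(H+2)2^{-h/2}\,\LP\le\OPT/4 .
\end{equation}
Let $h$ be the largest even integer not exceeding $\frac\epsilon2\log n$. If $h<h_0$, then $\epsilon=O(\log\log n/\log n)$ and so $\log\log n=O(\log\frac1\epsilon)$. In this case Theorem~\ref{thm:poly}(a) suffices, and $\LP$ is the deterministic estimate.

Otherwise run Algorithm~\ref{alg:sub}. For $k=(H+1)2^h$ we have $k\log n\le2^{2h}\le n^\epsilon$ by \eqref{eq:h}. So step 2 takes time $2^{O(n^\epsilon)}\cdot\poly$ by Lemma~\ref{lem:dp}. The other steps take polynomial time.

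Let $\xi=\val(J)$ be the value of the LP solved in step 3. The local tasks of an optimum solution are $k$-thin, and its global tasks give a solution of this LP. Hence
\[\OPT\le p(S_1)+\xi .\]
If $\xi<\OPT/2$, then $S_1$ is a 2-approximation.

Suppose $\xi\ge\OPT/2$. We have $y(V)\le(H+2)\LP\le16^H$, so $y$ satisfies \eqref{eq:y}. Every task with $x_j>0$ is global, so it has $R_j\ge2^hp_j$ and is long. By \eqref{eq:h}, Lemma~\ref{lem:long} discards value at most $\OPT/4\le\xi/2$. It produces $O(\log(2+H/h))=O(\log\frac1\epsilon)$ classes. Lemma~\ref{lem:prune} now gives
\[\Ex[p(S_2)]\ge\frac{\xi}{O(\log\frac1\epsilon)}\ge\frac{\OPT}{O(\log\frac1\epsilon)}.\]

In both cases $\xi\le O(\log\frac1\epsilon)\cdot\OPT$. So $p(S_1)+\xi$ is the required deterministic estimate. Undoing the normalization of profits costs a further factor of 4.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inter}]
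In the proof of Theorem~\ref{thm:poly}(b) we have $\alpha(n)<t/20$ for large $N$. A polynomial-time algorithm for the gap problem would therefore solve \textsc{3SAT} in quasi-polynomial time, contradicting ETH.

For any fixed $\epsilon>0$ and all large $n$, the estimate in Theorem~\ref{thm:main}(a) is within a factor $\alpha(n)$ of $\OPT$. So the gap problem can be solved in time $2^{O(n^\epsilon)}\cdot\poly$ for every fixed $\epsilon$. Suppose \textsc{3SAT} with $\nu$ variables reduced to it in time $O(\nu^a)$ for a constant $a\ge1$. Taking $\epsilon=1/(2a)$ would solve \textsc{3SAT} in time $2^{O(\sqrt\nu)}$, again contradicting ETH.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACEW18} A.~Adamaszek, P.~Chalermsook, A.~Ene, and A.~Wiese. Submodular unsplittable flow on trees. {\em Math. Program.} 172, 2018.
\bibitem{AF17} S.~Ahmadian and Z.~Friggstad. Further approximations for demand matching: matroid constraints and minor-closed graphs. arXiv:1705.10396, 2017.
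\bibitem{ABS15} S.~Arora, B.~Barak, and D.~Steurer. Subexponential algorithms for unique games and related problems. {\em J. ACM} 62(5), 2015.
\bibitem{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. {\em J. ACM} 45(3), 1998.
\bibitem{BSW14} P.~Bonsma, J.~Schulz, and A.~Wiese. A constant-factor approximation algorithm for unsplittable flow on paths. {\em SIAM J. Comput.} 43(2), 2014.
\bibitem{CCGK07} A.~Chakrabarti, C.~Chekuri, A.~Gupta, and A.~Kumar. Approximation algorithms for the unsplittable flow problem. {\em Algorithmica} 47(1), 2007.
\bibitem{CEK09} C.~Chekuri, A.~Ene, and N.~Korula. Unsplittable flow in paths and trees and column-restricted packing integer programs. {\em APPROX}, 2009.
\bibitem{CMS07} C.~Chekuri, M.~Mydlarz, and F.~B. Shepherd. Multicommodity demand flow in a tree and packing integer programs. {\em ACM Trans. Algorithms} 3(3), 2007.
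\bibitem{CVZ14} C.~Chekuri, J.~Vondr\'ak, and R.~Zenklusen. Submodular function maximization via the multilinear relaxation and contention resolution schemes. {\em SIAM J. Comput.} 43(6), 2014.
\bibitem{CN06} J.~Chuzhoy and J.~Naor. New hardness results for congestion minimization and machine scheduling. {\em J. ACM} 53(5), 2006.
\bibitem{CKW09} M.~Cygan, {\L}.~Kowalik, and M.~Wykurz. Exponential-time approximation of weighted set cover. {\em Inf. Process. Lett.} 109(16), 2009.
\bibitem{F98} U.~Feige. A threshold of $\ln n$ for approximating set cover. {\em J. ACM} 45(4), 1998.
\bibitem{FG15} Z.~Friggstad and Z.~Gao. On linear programming relaxations for unsplittable flow in trees. {\em APPROX}, 2015.
\bibitem{GVY97} N.~Garg, V.~V. Vazirani, and M.~Yannakakis. Primal-dual approximation algorithms for integral flow and multicut in trees. {\em Algorithmica} 18(1), 1997.
\bibitem{GP26} M.~X. Goemans and Y.~Pan. A better-than-3 approximation algorithm for demand matching via knapsack intersection LP and contention resolution. arXiv:2609.17932, 2026.
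\bibitem{GMW22} F.~Grandoni, T.~M\"omke, and A.~Wiese. A PTAS for unsplittable flow on a path. {\em STOC}, 2022.
\bibitem{HK03} E.~Halperin and R.~Krauthgamer. Polylogarithmic inapproximability. {\em STOC}, 2003.
\bibitem{IP01} R.~Impagliazzo and R.~Paturi. On the complexity of $k$-SAT. {\em J. Comput. Syst. Sci.} 62(2), 2001.
\bibitem{P11} O.~Parekh. Iterative packing for demand and hypergraph matching. {\em IPCO}, 2011.
\bibitem{R98} R.~Raz. A parallel repetition theorem. {\em SIAM J. Comput.} 27(3), 1998.
\bibitem{SV07} F.~B. Shepherd and A.~Vetta. The demand-matching problem. {\em Math. Oper. Res.} 32(3), 2007.
\bibitem{W15} B.~Walczak. Triangle-free geometric intersection graphs with no large independent sets. {\em Discrete Comput. Geom.} 53(1), 2015.
\end{thebibliography}

\end{document}
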